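# Clustered colouring of $H$-minor-free graphs with $2\,\overline{\mathrm{td}}(H)-2$ colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** Norin, Scott, Seymour and Wood conjectured that if $H$ has connected treedepth $h$, then $H$-minor-free graphs can be coloured with $2h-2$ colours so that monochromatic components have bounded size. We prove this conjecture. The bound is best possible for every $h\ge2$, and the best previous bound was $3h-3$. We also show that $H$-minor-free graphs have underlying treewidth at most $2h-3$. This too is best possible, and the previous bound was exponential in $h$.

## 1. Introduction

A colouring has *clustering* $c$ if every monochromatic component has at most $c$ vertices. The *clustered chromatic number* $\chi_\star$ of a graph class is the least number of colours with which its graphs can be coloured with bounded clustering. The *defective chromatic number* $\chi_\Delta$ is defined in the same way, with bounded monochromatic degree instead.

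Let $C_{h,d}$ be obtained from the complete $d$-ary tree with $h$ levels by joining every vertex to all its ancestors. The *connected treedepth* $\overline{\mathrm{td}}(H)$ is the least $h$ such that $H\subseteq C_{h,d}$ for some $d$.

Let $h=\overline{\mathrm{td}}(H)$. Norin, Scott, Seymour and Wood [12] proved that $H$-minor-free graphs have $\chi_\star\le2^{h+1}-4$. They conjectured that $\chi_\star\le 2h-2$, and showed that $2h-2$ colours are needed when $H=C_{h,3}$.

The best known general bound is $3h-3$, due to Liu [10]. The conjectured bound was known for graphs of bounded pathwidth [13] and of bounded treewidth [10], and hence for planar $H$. Sharper bounds are known for special graphs $H$, including complete and complete bipartite graphs [3].

**Theorem 1.** *For every graph $H$ with $h=\overline{\mathrm{td}}(H)\ge2$ there is $c$ such that every $H$-minor-free graph has a $(2h-2)$-colouring with clustering $c$.*

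A minor-closed class with $\chi_\Delta=m$ excludes some $C_{m+1,d}$. Thus $\chi_\star\le2\chi_\Delta$ for every proper minor-closed class. This improves the factor $3$ of [10] to the optimal factor $2$.

The basic argument also gives a product structure theorem.

**Theorem 2.** *For every graph $H$ with $h=\overline{\mathrm{td}}(H)\ge2$ and every $w$ there is $c$ such that every $H$-minor-free graph of treewidth at most $w$ has a vertex partition into parts of size at most $c$ whose quotient has treewidth at most $2h-3$.*

In other words, the *underlying treewidth* of $H$-minor-free graphs is at most $2h-3$. This is optimal, since the examples of [12] that need $2h-2$ colours have bounded treewidth. Dujmović et al. [4] proved a bound exponential in $h$ and asked for a polynomial one. Their $c$ is linear in $w$, which we do not claim. A linear bound on the underlying treewidth was known when $H$ is an apex-tree [1].

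**Method.** We use the key idea of Hodor, La, Micek and Rambaud [6]. One excludes a *rich* model instead of a minor, takes hitting sets for families of smaller rich models, and gains a level of the excluded graph from a vertex adjacent to many disjoint members of such a family. Here richness will mean adjacency to prescribed coloured vertices, and each level will pay for two colours.

Peeling off hitting sets also appears in [4, 8]. Models in which only the leaves need be adjacent to their ancestors come from [12]. A related way of assembling models of $C_{h,d}$ appears in [10].

## 2. Rich models

Fix $H$, and put
$$h=\overline{\mathrm{td}}(H)\ge2,\qquad q=2h-2,\qquad d=|V(H)|+1 .$$
"Bounded" means bounded by a function of $H$ (and of $w$ in the proof of Theorem 2). A vertex set is *connected* if it is nonempty and induces a connected subgraph.

Let $A$ be a set of vertices of a graph. All the following objects are disjoint from $A$.

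* An *$A$-model of height $1$* is a connected set containing a neighbour of every vertex of $A$. It is its own unique *leaf*.
* An *$A$-model of height $j+1$* consists of $d$ disjoint $A$-models of height $j$ and a *centre*. The centre is a further connected set, disjoint from them and adjacent to all their leaves. Their leaves are the leaves of the new model.
* An *$A$-bundle of rank $2j$* consists of $d+2$ disjoint $A$-models of height $j$.
* An *$A$-cone of rank $1$* is an $A$-model of height $1$. An *$A$-cone of rank $2j+1$* is an $A$-bundle of rank $2j$ together with a centre adjacent to all its leaves.

Bundles and cones are called *gadgets*. Cones are connected, and an $A$-gadget is an $A'$-gadget for every $A'\subseteq A$. We use three facts.

**(G1)** Any $d+2$ disjoint $A$-cones of rank $i$ contain an $A$-bundle of rank $i+1$.

**(G2)** If $z\notin A$, an $(A\cup\{z\})$-bundle of rank $i$, with centre $\{z\}$, is an $A$-cone of rank $i+1$.

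**(G3)** In an $H$-minor-free graph every gadget has rank at most $q$.

The first two are immediate. For (G3), a model of height $j$ contains a $C_{j,d-1}$ minor in which every branch set contains a leaf. This follows by induction, merging the centre with one of the $d$ submodels. A gadget of rank greater than $q$ contains a model of height $h$, and hence an $H$ minor.

We also use two standard facts.

**Helly property** [14, (8.7)]. Given a tree-decomposition and a family of connected subgraphs, either $m$ members are disjoint, or at most $m-1$ bags together meet every member.

**Closing a set of nodes.** To *close* a set $X$ of nodes of a rooted tree, add the root and all lowest common ancestors. The result has at most $2|X|+1$ nodes. Each component of its complement has one neighbour above it and at most one below it.

### Proof of Theorem 2

Fix a rooted tree-decomposition of $G$ of width at most $w$. Let $K$ be a connected set such that $N(K)$ lies in the union of two bags. Select these two bags and a bag meeting $K$.

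For each $A\subseteq N(K)$ and odd $i\le q$ such that $K$ has no $d+2$ disjoint $A$-cones of rank $i$, also select at most $d+1$ bags meeting all such cones. Close the set of selected nodes, and let $Y(K)$ be the set of vertices of $K$ in the resulting bags.

The set $Y(K)$ is nonempty and has bounded size. The neighbourhood of each component of $G[K\setminus Y(K)]$ again lies in two bags. By (G1), for $A\subseteq N(K)$:

$(*)$ if $K\setminus Y(K)$ contains an $A$-cone of rank $i$, then $K$ contains an $A$-bundle of rank $i+1$.

Start with the components of $G$ and recurse on the components of $G[K\setminus Y(K)]$. The sets $Y(K)$ partition $V(G)$.

Let $K_1\supset\dots\supset K_n$ be an initial segment of a branch of the recursion. Let $A$ consist of at most one vertex from each of $Y(K_1),\dots,Y(K_{n-1})$. We claim that if $K_n$ contains an $A$-gadget of rank $i$, then $|A|+i\le q$.

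For $n=1$ this is (G3). If $A$ misses $Y(K_{n-1})$, use induction directly. Otherwise let $z\in A\cap Y(K_{n-1})$. Then $K_{n-1}$ contains an $(A\setminus\{z\})$-gadget of rank $i+1$, by (G2) if $i$ is even and by $(*)$ if $i$ is odd. Induction again proves the claim.

Taking $i=1$ shows that each $N(K)$ meets at most $q-1$ parts. Give $K$ the bag consisting of $Y(K)$ and the parts meeting $N(K)$. For each component of $G$ this is a tree-decomposition of the quotient, of width at most $q-1=2h-3$. ∎

### Gaining two levels at once

An *$A$-pair of height $j\ge1$* consists of a set $U$ of two vertices outside $A$, called *hubs*, and an $(A\cup U)$-bundle of rank $2j$. An *$A$-triple* is defined in the same way with three hubs. An $A$-pair of height $0$ is an $A$-model of height $1$. Pairs and triples are connected.

**Lemma 3.** *All sets below are disjoint from $A$.*

*(a) Let $F_0,\dots,F_{d+2}$ be disjoint connected sets. Suppose that each $F_i$ with $i\ge1$ is adjacent to $F_0$ and contains an $A$-pair of height $j$. Then their union contains an $A$-cone of rank $2j+3$.*

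*(b) A connected set containing $2d+4$ disjoint $A$-triples of height $j\ge1$ contains an $A$-cone of rank $2j+3$.*

*Proof.* Part (a) is immediate for $j=0$, so let $j\ge1$.

Suppose that at most one vertex of a pair, or at most two vertices of a triple, are marked. Choose an unmarked hub and $d$ models of the bundle with no marked vertex. Together they form an $A$-model of height $j+1$. The *remainder* of the pair or triple is connected, contains the marked vertices, and is adjacent to every leaf of this model.

For (a), join $F_0$ to the pair in $F_i$ by a path through $F_i$ that meets the pair only in its last vertex, and mark that vertex. Then $F_0$, the paths and the remainders form a centre for the $d+2$ models.

For (b), contract each triple to a vertex and take a minimal tree containing these $2d+4$ vertices. All its leaves are contracted triples, and a tree has more leaves than vertices of degree at least three. So $d+2$ of the triples have degree at most two in the tree. In each of these, mark the ends of the tree edges and split off a model as above. What remains of the expanded tree is connected, and is a centre for these models. ∎

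## 3. Quoted results

A *near-embedded graph with parameter $k$* is a graph $G_0\cup G_1\cup\dots\cup G_r$, with $r\le k$, satisfying the following.

* $G_0$ is embedded in a surface of Euler genus at most $k$.
* The *vortices* $G_1,\dots,G_r$ are disjoint and are assigned disjoint closed discs in the surface.
* The disc of $G_i$ meets $G_0$ exactly in the vertices $\omega_1,\dots,\omega_m$ of $G_0\cap G_i$, which lie on its boundary in this order.
* $G_i$ has a path-decomposition $(U_1,\dots,U_m)$ of width at most $k$ with $\omega_j\in U_j$.

We call $U_j$ the *vortex bag of $\omega_j$*. By adding edges, we take vortex bags to be cliques.

We use the following form of the Robertson–Seymour structure theorem.

**Theorem A** (Diestel, Kawarabayashi, Müller, Wollan [2, Theorem 4]). *There is $k=k(H)$ such that every $H$-minor-free graph $G$ has a rooted tree-decomposition $(W_x)$ and apex sets $D_x\subseteq W_x$, with $|D_x|\le k$, satisfying the following. Each $G[W_x\setminus D_x]$ is a spanning subgraph of a near-embedded graph with parameter $k$. For each child $y$ of $x$, we have $W_x\cap W_y\subseteq D_y$, and $(W_x\cap W_y)\setminus D_x$ lies in a vortex bag of this near-embedded graph or is a clique of size at most three in its $G_0$.*

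A *layering* is a map $\lambda$ from the vertices to the nonnegative integers such that $|\lambda(u)-\lambda(v)|\le1$ for every edge $uv$. The *$\lambda$-width* of a tree-decomposition is the largest number of vertices that one bag has in one layer.

**Theorem B** (Dujmović, Morin, Wood [5]). *A near-embedded graph has a layering $\lambda$ and a tree-decomposition whose $\lambda$-width is bounded in terms of its parameter.*

**Theorem C** (Hodor, La, Micek, Rambaud [7, Theorem 7]). *Let $F$ be a nonempty forest and let $X\subseteq V(G)$. Suppose that $G$ has no minor model of $F$ in which every branch set meets $X$. Then there are $S\supseteq X$ and a path-decomposition of $G[S]$ of width at most $2|V(F)|-2$ such that the neighbourhood of each component of $G-S$ lies in a bag.*

The next statement is [11, Lemma 14], with its definitions written out.

**Theorem D** (Liu, Wood). *Let $Q$ have no $K_{s,t}$ subgraph, and let it have a layering $\lambda$ and a tree-decomposition of $\lambda$-width at most $w$. Let $L(v)\subseteq[s+2]$ be nonempty lists, and let $Y=\{v:|L(v)|=1\}$. Suppose that:*

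1. *$Y$ lies in one bag;*
2. *no colour of $L(v)$ is congruent to $\lambda(v)$ modulo $s+2$;*
3. *if $v\notin Y$ has exactly $m<s$ neighbours in $Y$, then $|L(v)|=s+1-m$ and $L(v)$ is disjoint from their lists.*

*Then $Q$ has an $L$-colouring with clustering bounded in terms of $s,t,w$.*

We need a consequence in which layer $0$ requires one colour fewer than the other layers.

**Corollary 4.** *Let $Q$ have a layering $\lambda$, a tree-decomposition of $\lambda$-width at most $w$, and lists $L(v)\subseteq[q]$. Put $\ell(v)=|L(v)|$ if $\lambda(v)=0$, and $\ell(v)=|L(v)|-1$ otherwise. Suppose that $\ell(v)\ge1$ for all $v$. Suppose also that, for every set $U$ of at most $q-1$ vertices, fewer than $t$ vertices $v$ with $\ell(v)\le|U|+1$ are adjacent to all of $U$. Then $Q$ has an $L$-colouring with clustering bounded in terms of $q,t,w$.*

*Proof.* Let $s=q-1$. Obtain $L'(v)$ from $L(v)$ by deleting any colour congruent to $\lambda(v)$ modulo $q+1$. Then $|L'(v)|\ge\ell(v)$.

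For each layer $j$ and each $i\in[q+1]$ with $i\not\equiv j\pmod{q+1}$, add a new vertex to layer $j$, with list $\{i\}$. Join it to the old vertices $v$ of layer $j$ with $i\notin L'(v)$. Each old vertex $v$ now has exactly $q-|L'(v)|$ new neighbours.

Consider a set of $s$ vertices, and let $U$ be the set of old vertices in it. An old common neighbour $v$ has at least $s-|U|$ new neighbours, so $\ell(v)\le|U|+1$. There are at most $q$ new common neighbours. So the new graph has no $K_{s,t+q}$ subgraph.

Let $Y$ be the set of vertices with singleton lists. Taking $U=\emptyset$ shows that $Y$ contains fewer than $t$ old vertices. Adding $Y$ to every bag therefore gives $\lambda$-width at most $w+q+t$.

If $v\notin Y$ has $m<s$ neighbours in $Y$, delete their colours from $L'(v)$. At least $q-m\ge2$ colours remain, and we keep exactly $q-m$ of them. Now apply Theorem D. ∎

## 4. Proof of Theorem 1

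Let $B\subseteq V(G)$. A colouring $\phi:B\to[q]$ is *safe* in $G$ if
$$|\phi(A)|+i\le q$$
whenever $A\subseteq B$ and there is an $A$-gadget of rank $i$ disjoint from $B$. Let $k$ be as in Theorem A.

**Proposition 5.** *There are $c_0,c\ge1$, depending only on $H$, with the following property. Let $G$ be $H$-minor-free, let $B,I\subseteq V(G)$ be disjoint with $|B\cup I|\le2k$, let $\phi:B\to[q]$ be safe, and let $\alpha\in[q]$. Then there are an extension of $\phi$ to a $q$-colouring of $G$ and a set $Z$ with $I\subseteq Z\subseteq V(G)\setminus B$ such that:*

1. *$|Z|\le c_0$, and every vertex of $Z$ has colour $\alpha$;*
2. *no edge with exactly one end in $B\cup Z$ is monochromatic;*
3. *$G-(B\cup Z)$ has clustering $c$.*

By (G3) the empty colouring is safe, so Theorem 1 follows by taking $B=I=\emptyset$.

We prove the proposition by induction on $|V(G)\setminus(B\cup I)|$. If this is zero, take $Z=I$.

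Here is the plan. We choose a near-embedded top part of $G$ and contract each remaining component to a vertex. We put the vortices, and all places where colours are scarce, into layer $0$ of a layering. We partition that layer by a refinement of the proof of Theorem 2 and colour the quotient by Corollary 4. Finally we extend the colouring into the contracted components by induction. No bound before that last step uses the induction hypothesis.

### Step 1. The top part

Take the decomposition of Theorem A. Select a bag containing each vertex of $B\cup I$, and a bag containing one further vertex. For every $A\subseteq B$ and odd $i\le q$ such that $V(G)\setminus B$ contains no $d+2$ disjoint $A$-cones of rank $i$, select at most $d+1$ bags meeting all such cones.

Close the selected nodes to obtain a set $X$ of bounded size, and put
$$W=\bigcup_{x\in X}W_x,\qquad B'=B\cup I\cup\bigcup_{x\in X}D_x .$$
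Give $B'\setminus B$ colour $\alpha$. Safety, (G1) and (G2) give the following.

**(S1)** If $A\subseteq B$ and an $A$-cone of rank $i$ avoids $W$, then $|\phi(A)|+i+1\le q$.

**(S2)** If $A\subseteq B$, $z\notin B$, and an $(A\cup\{z\})$-bundle of rank $i$ avoids $B$, then $|\phi(A)|+i+1\le q$.

**(S3)** If $A\subseteq B'$ and an $A$-bundle of rank $i$ avoids $B'$, then $|\phi(A)|+i\le q$.

Here (S3) follows from safety if $A\subseteq B$, and from (S2) otherwise.

Obtain $\Gamma$ from $G-B'$ by contracting each component $P$ of $G-W$ to a vertex $p$. Call these vertices *pendant* and the other vertices of $\Gamma$ *real*. No two pendant vertices are adjacent. A subset of $V(\Gamma)$ *contains* a gadget, pair or triple if its preimage in $G$ does. Let $\Gamma^+$ be obtained from $\Gamma$ by making $N_\Gamma(p)$ a clique for every pendant $p$.

Since $X$ is closed, $N_G(P)$ lies in the union of at most two adhesion sets, so $|N_G(P)|\le2k$. The lower adhesion set, if there is one, lies in $B'$. Hence $N_\Gamma(p)\subseteq (W_x\cap W_y)\setminus D_x$ for some $x\in X$ and some child $y$ of $x$.

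The sets $W_x\setminus D_x$ are pairwise disjoint, and no edge joins two of them. Take the connected sum of the surfaces of the nodes of $X$. This gives a near-embedded graph $G_0\cup\dots\cup G_r$ with bounded parameter such that:

* it contains the subgraph of $\Gamma^+$ induced by the real vertices;
* for each pendant $p$, the set $N_\Gamma(p)$ lies in a vortex bag or is a clique of size at most three in $G_0$.

### Step 2. Layer zero

A connected set of at most $d+4$ vertices of $\Gamma$ is *critical* if, for some $A\subseteq B'$, it contains

* an $A$-cone of rank $i$ with $|\phi(A)|+i+1>q$, or
* an $A$-pair of height $j$ with $|\phi(A)|+2j+4>q$.

**Claim 1.** *There is a set $S\subseteq V(\Gamma)$ that meets every critical set and contains $N_\Gamma(p)$ for every pendant $p\in S$. Moreover, $\Gamma^+$ has a tree-decomposition $\mathcal D$ in which each bag has boundedly many vertices of $S$, and each vertex outside $S$ lies in exactly one bag.*

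*Proof.* Let $m\ge1$ be a bounded upper bound on the number of possible reasons, $(A,i)$ or $(A,j)$, for being critical. Take a maximal family of disjoint critical sets and contract each member to a vertex. Let $F$ consist of $m(d+2)$ disjoint stars, each with $m(d+2)$ leaves.

Suppose that $F$ has a model with a contracted member in every branch set. By the pigeonhole principle, there are $d+2$ stars, each with $d+2$ leaves, such that all these leaves contain sets that are critical for the same reason. If the reason is a cone, (G1) contradicts (S3). If it is a pair, Lemma 3(a) and (G1) give an $A$-bundle of rank $2j+4$, again contradicting (S3).

Now apply Theorem C and undo the contractions. We obtain a set $S_0$ containing the whole family, and a path-decomposition of $\Gamma[S_0]$ of bounded width. By maximality of the family, $S_0$ meets every critical set.

For each component $C$ of $\Gamma-S_0$, attach the leaf bag $V(C)\cup N_\Gamma(C)$. For each pendant $p\in S_0$, add $N_\Gamma(p)$ to $S_0$ and to every bag containing $p$. This gives $S$ and $\mathcal D$. ∎

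Let $\Lambda$ consist of $N_{\Gamma^+}[S]$, the real vertices in vortices, and the pendant vertices whose neighbourhood is a nonempty subset of a vortex bag. The definitions give:

**(L1)** If $p\in\Lambda$ is pendant, then $N_\Gamma(p)\subseteq\Lambda$.

**(L2)** If $y\notin\Lambda$, then no subset of $N_\Gamma[y]$ is critical. If $y$ is pendant, it has at most three neighbours. If $y$ is real, all its edges to real vertices lie in $G_0$.

**Claim 2.** *$\Gamma^+$ has a layering $\lambda$ with layer $0$ equal to $\Lambda$, and a tree-decomposition $(V_x:x\in V(T))$ of bounded $\lambda$-width. We may take $T$ to have maximum degree at most three, and each pendant vertex to lie in exactly one bag.*

*Proof.* Add to each vortex a vertex adjacent to all its vertices, and apply Theorem B. Each vortex then meets at most three layers. Restrict to the real vertices. Insert each pendant vertex in a new leaf bag with its neighbours, and in the layer of a neighbour if it has one. We obtain a layering $\lambda_0$ of $\Gamma^+$ and a tree-decomposition $\mathcal D_0$ of bounded $\lambda_0$-width.

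Let $D$ be a bag of $\mathcal D$. Every vertex of $D\setminus S$ has all its neighbours in $D$. So each vertex of $\Lambda\cap D$ is within distance one of $S\cap D$ or of a vortex. Hence the set of integers $E_D=\lambda_0(\Lambda\cap D)\cup\{0\}$ has bounded size.

Put $\lambda=0$ on $\Lambda$. For $v\notin\Lambda$, let $D$ be the unique bag of $\mathcal D$ containing $v$, and put
$$\lambda(v)=\max\{1,\operatorname{dist}(\lambda_0(v),E_D)\}.$$
This is a layering. Within any bag $D$, each of its layers meets boundedly many layers of $\lambda_0$.

For each $D$, restrict $\mathcal D_0$ to $D$ and add $S\cap D$ to all its bags. Join these decompositions along the edges of the tree of $\mathcal D$. The result has bounded $\lambda$-width. Finally, move each pendant vertex $p$ to its own leaf bag $N_\Gamma[p]$, and split nodes of degree greater than three. ∎

Let $J$ be the subgraph of $\Gamma$ with vertex set $N_\Gamma[\Lambda]$ whose edges are those with an end in $\Lambda$. Each bag $V_x$ contains boundedly many vertices of $J$.

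**Claim 3.** *There is a bounded $M\ge2d+4$ such that no two real vertices $u,u'\in V(J)\setminus\Lambda$ are joined by $M$ internally disjoint paths in $J$.*

*Proof.* Consider a family of internally disjoint $u$–$u'$ paths in $J$. On each path, the vertex $x$ following $u$ lies in $\Lambda\setminus S$, and is real by (L1). Thus $ux\in E(G_0)$. Bypass the pendant vertices of the paths using edges of $\Gamma^+$, so that the paths lie in $G_0\cup\dots\cup G_r$.

Either $x$ lies on the boundary of a vortex disc, or $x$ is in no vortex and has a neighbour $z\in S$. In the second case $z$ is real and $xz\in E(G_0)$. Also $u,x,z$ lie in the unique bag of $\mathcal D$ containing $u$, so there are boundedly many choices of $z$.

It therefore suffices to bound the number $n\ge3$ of paths whose second vertices $x_1,\dots,x_n$ satisfy one of the following.

1. They lie, in this order, on the boundary of the same vortex disc. In this case draw a new vertex $z$ in that disc and join it to them.
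2. They are in no vortex and are adjacent in $G_0$ to the same $z\in S$. In this case number them in cyclic order around $z$.

The edges $ux_i$ and $zx_i$ form an embedded $K_{2,n}$. If the surface has Euler genus $g$, this graph has at least $n-g$ faces, by Euler's inequality. Every face contains at least one of the $n$ angles at $z$. So at most $2g$ of these angles share a face with another.

Call $i\in[n-1]$ *good* if the face at the angle $x_izx_{i+1}$ contains no other angle at $z$, does not contain $u'$, and meets no vortex disc other than the one in case 1. All but at most $2g+r+1$ of these indices are good. The face of a good index $i$ has boundary $ux_izx_{i+1}$.

Define a set $Y$ as follows, regarding $0$ and $n$ as not good. Whenever $j-1$ or $j$ is not good, include $x_j$ and, in case 1, its vortex bag. In case 2 also include $z$. Then $Y$ has bounded size and contains neither $u$ nor $u'$.

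For a maximal interval $a,\dots,b-1$ of good indices, let $C$ consist of $x_a,\dots,x_b$ and the vertices of $G_0$ in the corresponding faces. In case 1, also include all vortex bags from that of $x_a$ to that of $x_b$.

A vortex vertex of $C\setminus Y$ occurs only in bags strictly between these two. A vertex of $G_0$ in $C\setminus Y$ therefore lies in one of the chosen faces, or is some $x_j$ with $a<j<b$. Hence every neighbour of $C\setminus Y$ lies in $C\cup Y\cup\{u\}$.

Every $x_j$ lies in $Y$ or in such a set $C$, and $u'$ lies in none of them. So each path has an internal vertex in $Y$, and $n\le|Y|$. ∎

### Step 3. Partitioning $J$

Let $\widehat J$ be the subgraph of $G$ on $B'$ and the preimage of $V(J)$ that has the following edges: those inside contracted components, those giving edges of $J$, and those incident with $B'$. Whenever we say that a subgraph of $J$ contains a gadget or triple, we mean one in $\widehat J$.

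A *region* is a subtree $R$ of $T$ with $|N_T(R)|\le2$. Let $J_R$ be the subgraph of $J$ induced by the vertices that occur only in bags of $R$. Then $N_J(J_R)$ has bounded size.

A *kind* for $R$ is a description "$A$-cone of rank $i$" or "$A$-triple of height $j$". Here $i,j\le q$, and $A$ consists of vertices of $B'$ and real vertices of $N_J(J_R)$. There are boundedly many kinds.

A component of $J_R$ is *rare* if it contains an object of some kind that occurs in fewer than $M$ components of $J_R$. Otherwise it is *common*. There are boundedly many rare components.

For each rare component $K$ and each kind, consider the connected subgraphs of $K$ containing an object of that kind. If no $M$ of them are disjoint, select at most $M-1$ nodes of $R$ whose bags meet them all. Also select the nodes of $R$ with a neighbour outside $R$. Root $R$ arbitrarily and close the selected nodes, obtaining a nonempty set $X_R$ of bounded size.

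Let $Y_R$ be the set of vertices of $J_R$ in the bags of $X_R$. It has bounded size, and the construction gives the following for each component $K$ of $J_R$.

**(R)** If $K$ is common and contains an object of some kind, then $J_R$ has $M$ disjoint connected subgraphs that each contain such an object. If $K$ is rare and $K-Y_R$ contains an object of some kind, then $K$ itself has $M$ such subgraphs.

The components of $R-X_R$ are regions, called the *children* of $R$. There are boundedly many, since $T$ has maximum degree at most three. Start with $R=T$ and recurse on the children.

A *state* is a pair $\nu=(R,K)$, where $R$ occurs in this recursion and $K$ is a component of $J_R$. It is rare or common according as $K$ is. Put $Y(\nu)=V(K)\cap Y_R$.

Add a root state $\nu_0$ with $Y(\nu_0)=\emptyset$, and make it the parent of all states $(T,K)$. The parent of any other state $(R',K')$ is $(R,K)$, where $R$ is the parent of $R'$ and $K\supseteq K'$.

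The sets $Y(\nu)$ are disjoint and cover $V(J)$. For a state $(R,K)$, the vertices of $K$ belong to that state and its descendants, and the vertices of $N_J(K)$ belong to its proper ancestors. Since a pendant vertex lies in just one bag, we also have:

**(P)** If $p\in\Lambda\cap Y(\nu)$ is pendant, then each neighbour of $p$ in $\Gamma$ belongs to $\nu$ or to an ancestor of $\nu$.

Label the root and all common states $0$. Give a rare state its parent's label plus one, modulo $5$. Cut the tree of states just above each state labelled $0$, and call the resulting subtrees *groups*. The union of the sets $Y(\nu)$ over a group is a *piece*. Each state has boundedly many rare children, so pieces have bounded size.

The *top piece* is the piece of the group containing $\nu_0$. Let $Z$ consist of $B'\setminus B$ and the real vertices of the top piece. Give all of $Z$ colour $\alpha$. The bound on $|Z|$ defines $c_0$.

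Let $A$ consist of vertices of $B'$ and real vertices of $J$, with $\phi$ injective on $A\cap(B\cup Z)$. Call $A$ *spread* if no piece contains two of its vertices. Call it *almost spread* if this holds after deleting at most one vertex.

The next claim is the analogue of the claim in the proof of Theorem 2. Lemma 3(b) pays for the one exceptional vertex.

**Claim 4.** *Let $\nu_0,\nu_1,\dots,\nu_n$ be a descending path of states, with $n\ge1$ and $\nu_f=(R_f,K_f)$. Let $A\subseteq B'\cup Y(\nu_1)\cup\dots\cup Y(\nu_{n-1})$. Then $|A|+i\le q$ in each of the following cases.*

*(a) $A$ is almost spread, and $J_{R_n}$ contains an $A$-bundle of rank $i$.*

*(b) $A$ is spread, $\nu_n$ has label $0$, and $K_n$ contains an $A$-gadget of rank $i$.*

*Proof.* (a) We use induction on $n$. For $n=1$, use (S3).

Call an index $f$ *occupied* if $A$ meets $Y(\nu_f)$. If $n-1$ is not occupied, induction applies directly. Otherwise choose $f\le n-1$ minimal such that $f,\dots,n-1$ are occupied and $\nu_{f+1},\dots,\nu_{n-1}$ are rare. Let $A^+$ be the set of vertices of $A$ in the states $\nu_f,\dots,\nu_{n-1}$, and let $A^-=A\setminus A^+$.

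This run of states meets at most two groups, since a middle group would contribute five vertices of $A$ to one piece. Hence $|A^+|\le3$.

*Suppose that $|A^+|\le2$.* By (G2), a vertex of $A\cap Y(\nu_f)$ and the bundle form an $A^-$-cone of rank $i+1$. The cone is connected, so it lies in $K_f$.

* If $\nu_f$ is common, then (R) and (G1) give an $A^-$-bundle of rank $i+2$ in $J_{R_f}$.
* If $\nu_f$ is rare and $f\ge2$, then $f-1$ is not occupied. The cone lies in $K_{f-1}-Y_{R_{f-1}}$, so (R) and (G1) give such a bundle in $J_{R_{f-1}}$.

In both cases induction gives $|A^-|+i+2\le q$, as required. In the remaining case $f=1$ and $\nu_1$ is rare. The run has at most two states, so $A^+\subseteq Z$. Thus $A$ consists of one vertex of $Z$ and distinctly coloured vertices of $B$, and (S2) applies.

*Suppose that $|A^+|=3$.* The run meets exactly two groups, and their pieces contain no other vertex of $A$. Some rare state $\nu_m$ with $f<m\le f+2$ has label $0$. So $\nu_{m-4},\dots,\nu_{m-1}$ have labels $1,2,3,4$ and lie in one group. It follows that $f\ge3$, that $\nu_{f-2}$ and $\nu_{f-1}$ are rare, and that neither $f-2$ nor $f-1$ is occupied.

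The set $A^+$ and the bundle form an $A^-$-triple of height $i/2$ in $K_f$. By (R), the connected graph $K_{f-1}$ contains $M$ disjoint such triples. By Lemma 3(b), it contains an $A^-$-cone of rank $i+3$. By (R) and (G1), $K_{f-2}$ contains an $A^-$-bundle of rank $i+4$. Induction gives $|A^-|+i+4\le q$, which suffices.

(b) If $i$ is even, use (a). If $i$ is odd and $\nu_n$ is common, then (R) and (G1) give an $A$-bundle of rank $i+1$ in $J_{R_n}$, and again we use (a).

If $i$ is odd and $\nu_n$ is rare, then $n\ge5$. Put $A^-=A\setminus Y(\nu_{n-1})$, so that $|A^-|\ge|A|-1$. By (R) and (G1), $J_{R_{n-1}}$ contains an $A^-$-bundle of rank $i+1$. Now (a) applies. ∎

### Step 4. Colouring the quotient

Partition $V(\Gamma)\setminus Z$ into *parts* as follows. For each piece $\Pi$ other than the top piece, $\Pi\cap\Lambda$ is a part if it is nonempty. Every remaining vertex is a part by itself.

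Let $Q$ be the quotient of $\Gamma-Z$ by this partition. Only vertices of layer $0$ are identified, so $\lambda$ is a layering of $Q$.

**Claim 5.** *$Q$ has a tree-decomposition of bounded $\lambda$-width.*

*Proof.* The sets $X_R\cup N_T(R)$, indexed by the tree of regions, form a tree-decomposition of $T$. Replacing each node $x$ by $V_x$ gives a tree-decomposition of $\Gamma$ of bounded $\lambda$-width.

Replace each bag by the union of the bags within distance four of it. The tree of regions has bounded degree, so the $\lambda$-width remains bounded. Every piece now lies in a single bag. We may therefore delete $Z$ and identify the vertices of each part. ∎

A *transversal* is a set $A\subseteq B'\cup V(\Gamma)$ that has at most one vertex in each part, and such that $\phi$ is injective on $A\cap(B\cup Z)$. A part *sees* $A$ if it contains a neighbour of every vertex of $A$. Adjacency to $B'$ is inherited from $G$.

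**Claim 6.** *Let $A$ be a transversal.*

*(a) If $|A|\ge q-2$, then boundedly many parts outside layer $0$ see $A$.*

*(b) If $|A|\ge q-1$, then boundedly many parts in layer $0$ see $A$.*

*Proof.* Pendant vertices have bounded degree, so we may assume that $A$ contains none. Put $A_0=A\cap B'$ and $U=A\setminus B'$.

(a) These parts are single vertices $y\notin\Lambda$.

* If $|U|\le1$, then $|\phi(A_0)|\ge q-3$. Such a vertex $y$ contains an $A_0$-pair of height $0$, so $\{y\}$ is critical. This contradicts (L2).
* If $|U|\in\{2,3\}$, then $|\phi(A_0)|\ge q-5$. Two vertices of $U$ and $d+2$ such vertices $y$ would contain an $A_0$-pair of height $1$, and so form a critical set. Since $S$ meets this set, one of the vertices $y$ would lie in $\Lambda$.
* If $|U|\ge4$, then by (L2) the vertices $y$ are real and are joined to $U$ in $G_0$. A surface of bounded genus contains $K_{3,n}$ only for bounded $n$.

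(b) We may assume that some part in layer $0$ sees $A$, so $U\subseteq V(J)$. We may also assume that $|A|=q-1$. For $a\in U$, let $(R_a,K_a)$ be the state to which $a$ belongs.

Call a piece *exceptional* if it is the top piece or meets one of the following sets:

* $Y_T$;
* $Y_{R_a}\cup N_J(J_{R_a})$, for $a\in U$;
* $Y_R$, for a child $R$ of some $R_a$.

The exceptional pieces contain boundedly many vertices in total. So it suffices to derive a contradiction when $\Pi\cap\Lambda$ sees $A$ for a non-exceptional piece $\Pi$. Let $(R,K)$ be the first state of its group.

Each $a\in U$ lies outside $\Pi$ and has a neighbour in $\Pi$. That neighbour lies in $J_{R_a}$, and hence in $K_a$. So $(R_a,K_a)$ is a proper ancestor of $(R,K)$.

On the path from $\nu_0$ to $(R,K)$, let $(R',K')$ be the state immediately after the last of these ancestors, or immediately after $\nu_0$ if $U=\emptyset$. Then $K\subseteq K'-Y_{R'}$. This is automatic if the two states differ, and holds because $\Pi$ is not exceptional if they coincide.

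The preimage of $K$ is an $A$-cone of rank $1$. By (R), $J_{R'}$ has $M$ disjoint connected subgraphs, each adjacent to every vertex of $A$. By Claim 3, at most one vertex of $U$ lies outside $\Lambda$. Since $A$ is a transversal, it is therefore almost spread. Claim 4(a) gives $|A|+2\le q$, a contradiction. ∎

For a part $y$, let $L(y)$ be the set of colours of $[q]$ that do not occur on its neighbours in $B\cup Z$. Define $\ell(y)$ as in Corollary 4. We first check that $\ell(y)\ge1$.

* If $y$ is outside layer $0$, it is a single vertex and is not critical. So it has at most $q-4$ colours on its neighbours in $B'$, and $|L(y)|\ge3$.
* If $y$ is a pendant vertex of the top piece, then (S1) with $i=1$ shows that it has at most $q-2$ colours on its neighbours in $B$. So $L(y)\ne\emptyset$.
* Every other part in layer $0$ is $\Pi\cap\Lambda$ for a piece $\Pi$ other than the top piece. Apply Claim 4(b) to the first state of its group, with $i=1$ and with $A$ a maximal distinctly coloured set of neighbours of $y$ in $B\cup Z$. This gives $L(y)\ne\emptyset$.

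Now let $U$ be a set of at most $q-1$ parts. Suppose that $y$ is adjacent to all of them and $\ell(y)\le|U|+1$. Choose a neighbour of $y$ in each part of $U$, and a neighbour in $B\cup Z$ of each colour outside $L(y)$. This gives a transversal seen by $y$. Its size is at least $q-1$ if $y$ is in layer $0$, and at least $q-2$ otherwise.

For fixed $U$ there are boundedly many such transversals. By Claim 6 there are boundedly many such parts $y$.

By Claim 5 and Corollary 4, $Q$ has an $L$-colouring with bounded clustering. Give each vertex the colour of its part, and continue to call the colouring $\phi$. Then $\Gamma-Z$ has clustering at most some bounded $c_1\ge1$, and none of its vertices has the colour of a neighbour in $B\cup Z$.

### Step 5. Extending into the pendant components

Let $P$ be a component of $G-W$, with pendant vertex $p$. Let $I_P$ be the set of vertices of $N_G(P)$ in the same part as $p$, and put
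$$B_P=N_G(P)\setminus I_P,\qquad G_P=G[V(P)\cup N_G(P)].$$

**Claim 7.** *The restriction of $\phi$ to $B_P$ is safe in $G_P$.*

*Proof.* Suppose that $A\subseteq B_P$ and that $V(P)\cup I_P$ contains an $A$-gadget of rank $i$. We may assume that $\phi$ is injective on $A$, and we must show that $|A|+i\le q$.

*Case 1: $p\notin\Lambda$.* Then $I_P=\emptyset$. Put $A_0=A\cap B'$ and $U=A\setminus B'$. By (L2), $|U|\le3$ and $N_\Gamma[p]$ is not critical.

* If $|U|\ge2$, then $N_\Gamma[p]$ contains an $A_0$-pair of height $\lfloor i/2\rfloor$. Hence $|A|+i\le|A_0|+2\lfloor i/2\rfloor+4\le q$.
* If $U=\emptyset$ and $i$ is even, use (S3).
* Otherwise $|U|\le1$, and $N_\Gamma[p]$ contains an $A_0$-cone of rank $i$ or, by (G2), of rank $i+1$. Hence $|A|+i\le|A_0|+i+1\le q$.

*Case 2: $p\in\Lambda$ lies in the top piece.* Then $I_P=\emptyset$, and $N_G(P)\subseteq B\cup Z$ by (P). If $A\subseteq B$, use the safety of the original colouring. Otherwise $A$ has exactly one vertex in $Z$. Use (S1) if $i$ is odd, and (S2) if $i$ is even.

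*Case 3: $p\in\Lambda$ lies in another piece $\Pi$.* Let $(R,K)$ be the first state of its group. By (L1), $I_P=N_\Gamma(p)\cap\Pi$, and the gadget is a gadget of $\widehat J$ contained in $K$. By (P), the vertices of $A\setminus B'$ belong to proper ancestors of $(R,K)$. They lie in $\Lambda$ and have distinct colours, so $A$ is spread. Claim 4(b) applies. ∎

We have $|B_P\cup I_P|\le2k$. Also $|V(P)|<|V(G)\setminus(B\cup I)|$, because $W$ contains $B\cup I$ and a further vertex. So we may apply the induction hypothesis to $G_P$, $B_P$, $I_P$ and the colour $\phi(p)$.

This colours $P$, keeps the colours of $N_G(P)$, and gives a set $Z_P\supseteq I_P$ of at most $c_0$ vertices of colour $\phi(p)$. No monochromatic edge leaves $V(P)\setminus Z_P$.

Do this for every $P$. Property 1 of Proposition 5 holds by Step 3. Property 2 holds by the choice of the lists, since the vertices of $V(P)\cap Z_P$ have the colour of $p$.

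A monochromatic component of $G-(B\cup Z)$ is of one of two types. It may lie in some $V(P)\setminus Z_P$, and then it has at most $c$ vertices by induction. Otherwise it projects into a monochromatic component of $\Gamma-Z$, with at most $c_0$ vertices above each vertex of $\Gamma$. It then has at most $c_0c_1$ vertices.

Thus property 3 holds with $c=c_0c_1$. This proves Proposition 5 and Theorem 1. ∎

**Remark.** The same bound $2h-2$ is conjectured for graphs with no odd $H$ minor [9]. Our argument does not address that case.
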